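# Stochastic flows for singular parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study systems of heat equations on the torus with bounded smooth coefficients and multiplicative Gaussian noise. We prove that, almost surely, no initial condition leads to explosion, so that these systems generate stochastic flows. The result covers space-time white noise in dimension one, the vector-valued generalised parabolic Anderson model in dimensions two and three, and spatially regular Wiener noise in any dimension. No maximum principle is used. Instead, we describe the nonlinearity near each point by the noise modulated with a steep affine phase, and we recover it from these descriptions by a reconstruction argument. We also show that the result is intrinsically probabilistic: there are a system of two equations and an admissible model for which the solution explodes in finite time.

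**Keywords:** stochastic PDEs, stochastic flows, regularity structures, non-explosion

*MSC class:* 60H15, 60H17, 60L30

## 1 Introduction

Our aim is to decide whether solutions to systems of the form

$$\partial_t u=\Delta u+b(u)+\sigma_i(u)\,\xi_i \tag{1.1}$$

can explode in finite time. The unknown $u$ takes values in $\mathbf R^m$ and the space variable belongs to $\mathbf T^d=\mathbf R^d/\mathbf Z^d$. The vector fields $b,\sigma_1,\dots,\sigma_q$ are smooth, bounded, and have bounded derivatives of all orders. The noise $\xi$ is Gaussian, and repeated indices are summed.

If $\xi$ is white in time and not too rough in space, Itô calculus gives a global solution for each initial condition, off a null set that depends on that initial condition. For ordinary SDEs, Kolmogorov's criterion merges these null sets and produces a stochastic flow [Kun90]. This argument fails on an infinite-dimensional state space, and the existence of flows for parabolic SPDEs with nonlinear multiplicative noise is a long-standing problem, see [Fla95, MZZ08]. If $\xi$ is white noise in space only, there is no Itô calculus, and even a single initial condition poses a problem.

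In both situations, the theory of regularity structures [Hai14] provides a flow up to a possible explosion time. Explosion has recently been excluded for scalar equations. To our knowledge, the case of systems has remained open.

To see the obstruction, suppose that $\xi$ has regularity $\beta-2$ with $\beta<1$ and that $\nabla u$ has size $M\gg1$. Then $\sigma_i(u)$ oscillates at frequency $M$, where the noise has amplitude $M^{2-\beta}$. Nothing in the regularity of $\xi$ prevents these two oscillations from resonating, in which case (1.1) behaves like

$$\partial_tu=\Delta u+O(|\nabla u|^{2-\beta}).$$

For $m=1$ this is harmless, since the gradient vanishes where $u$ is maximal. For $m\ge2$, the gradient of one component can drive the growth of another at a superlinear rate. We will see that this really happens for a suitable deterministic noise, and that it almost surely does not happen for Gaussian noise.

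The central idea of [Hai14] is to describe a distribution near each point by objects designed for the problem, and then to recover it from these local descriptions. We use this idea twice, on two different ranges of scales. The proof has three steps.

1. On scales up to slightly more than $1/M$, the usual model describes the solution. This gives an expansion over one short time step, with errors that are explicit in $M$.
2. On larger scales the usual model is useless, because $\sigma_i(u)$ oscillates too fast. We replace it by the distributions $\sigma_i(A)\xi_i$, where the profile $A$ is nearly affine and has a slope of size $M$. With high probability, these distributions are almost as small as $\xi$ itself, simultaneously for all relevant profiles.
3. A reconstruction argument for these local descriptions shows that the force acting on large scales is sublinear in $M$. This closes an a priori bound.

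### 1.1 Main results

We work under the following assumption. Solutions are always those of the fixed point problem associated with the model, which is recalled in Section 2.1.

**Assumption 1.1.** The noise $\xi$ is a centred Gaussian distribution on $\mathbf R\times\mathbf T^d$ such that

$$\mathbf E\,\xi_i(\psi)^2\lesssim r^{-3} \tag{1.2}$$

for all $r\le1$ and all smooth $\psi$ that are supported in a parabolic ball of radius $r$ and satisfy $|\psi|\le r^{-d-2}$. In addition, one of the following holds.

- **(S)** For some $\beta\in(\frac12,1)$, we are given an admissible model for the regularity structure of (1.1) which realises the symbols $\Xi_i$, of degree $\beta-2$, as $\xi_i$.
- **(W)** The $\xi_i$ are independent white noises, either in space-time with $d=1$ or in space with $d=3$, and the model is the BPHZ model.

**Theorem 1.2.** *Under Assumption 1.1, the following holds almost surely. For every $s\in\mathbf R$ and every $u_0\in\mathcal C(\mathbf T^d,\mathbf R^m)$, the solution $t\mapsto\Phi_{s,t}(u_0)$ to (1.1) started from $u_0$ at time $s$ exists for all $t\ge s$. The maps $\Phi_{s,t}$ are continuous and satisfy $\Phi_{t,t'}\circ\Phi_{s,t}=\Phi_{s,t'}$ for all $s\le t\le t'$. Moreover, there is a deterministic exponent $p$ and, for every $T$, an almost surely finite random variable $C_T$ such that*

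$$\sup_{t\in[0,T]}\|\Phi_{0,t}(u_0)\|_\infty\le C_T\bigl(1+\|u_0\|_{\mathcal C^{1/2}}\bigr)^p\qquad\text{for all }u_0\in\mathcal C^{1/2}.$$

The second result shows that no deterministic property of models can imply Theorem 1.2.

**Theorem 1.3.** *Let $d\ge1$ and $\beta\in(\frac23,1)$. Consider the system*

$$\partial_tu^1=\Delta u^1+\cos(u^2)\,\xi_1+\sin(u^2)\,\xi_2,\qquad \partial_tu^2=\Delta u^2+\cos(u^1)\,\xi_3+\sin(u^1)\,\xi_4, \tag{1.3}$$

*with noise symbols of degree $\beta-2$. There are a deterministic admissible model and a smooth initial condition for which the solution explodes in finite time.*

Theorem 1.2 is proved in Sections 2–4 and Theorem 1.3 in Section 5.

**Remark 1.4.** We make no claim about $\beta\le\frac12$ outside of case (W), nor about unbounded coefficients. Heuristically, the term of second order in the noise produces a force of size $|\nabla u|^{2-2\beta}$, which is sublinear only for $\beta>\frac12$. The two white noises in (W) lie exactly on this threshold, and they require an additional cancellation.

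### 1.2 Some examples

- *Space-time white noise in dimension one.* The Itô solution to (1.1) is a solution in the sense of case (W), after changing $b$ if necessary by a polynomial in the $\sigma_i$ and their derivatives. See [HP15] for $m=1$ and [BGHZ22, Thm 1.2] for systems. Theorem 1.2 therefore shows that systems of Itô stochastic heat equations generate a global stochastic flow.
- *The generalised parabolic Anderson model.* Here the $\xi_i$ are spatial white noises. Dimension two falls under (S) and dimension three under (W). Theorem 1.2 gives global well-posedness for any number of components.
- *Spatially regular Wiener noise.* If $\xi$ is white in time with bounded spatial covariance, then (1.2) holds in any dimension, even with $r^{-2}$ on the right. This includes finitely many Brownian motions with non-commuting vector fields $\sigma_i$. Since (S) allows any admissible model, the choice of stochastic integral plays no role.

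### 1.3 Related results

Flows for SPDEs with additive or linear multiplicative noise are classical [Fla95, MZZ08]. For nonlinear noise, rough path methods give local flows [DGT12]. They give global ones under boundedness conditions on the derivatives of the diffusion coefficient, viewed as a map between function spaces [HN22]. Composition operators do not satisfy these conditions in general. For space-time white noise, the local flow is due to Hairer and Pardoux [HP15]. That solutions can be global for each initial condition and still fail to form a flow is known even in finite dimensions [LS11].

For scalar singular equations with bounded coefficients, global bounds were obtained by Chandra, de Lima Feltes and Weber [CFW26] and by Shen, Zhu and Zhu [SZZ26a, SZZ26b]. Esquivel and Schwarzfischer [ES26] extended such bounds to the whole subcritical regime. The reliance of the first of these works on the maximum principle, and the difficulty caused by its absence for vector-valued equations, are discussed in [HZ24]. Theorem 1.3 shows that a bound in terms of the model alone cannot hold for systems.

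Closest in spirit to our proof is the work of Bringmann and Cao [BC24, BC26] on the Abelian Higgs and sine-Gordon equations. The idea of adapting the stochastic objects to large data, while keeping their bounds nearly independent of the data, comes from there. Their range for the sine-Gordon equation corresponds to $\beta>\frac12$. To treat all initial conditions at once, we take a union bound over finite families of discretised profiles. We borrow this device from Davie's proof of path-by-path uniqueness [Dav07].

### 1.4 Notations

We write $z=(t,x)$ and use the parabolic scaling, so that $|k|$ counts time derivatives twice. Functions on the torus are identified with periodic functions. The heat kernel of $\mathbf T^d$ is $P$, and $K$ is its usual truncation [Hai14, Lemma 7.7], taken to be even in $x$.

A *test function at scale* $r\le1$ is a smooth function $\psi$ supported in a parabolic ball of radius $r$, with $|D^k\psi|\le r^{-d-2-|k|}$ for all derivatives of order at most two. For $a\in(-2,0)$, the norm $\|\zeta\|_a$ of $\mathcal C^a$ is the supremum of $r^{-a}|\zeta(\psi)|$ over all $r$ and all such $\psi$. Since $a>-2$, the product of $\zeta\in\mathcal C^a$ with the indicator function of a time interval is well defined, as the limit of smooth cutoffs [Hai14, Prop. 6.9].

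We fix an integer $T\ge1$ and take all norms over times in $[-1,T+2]$. Implicit constants may depend on $T$, on the coefficients and on the exponents. Except in moment bounds, they may also depend on the norm of the model. They never depend on the initial condition or on the scales $L$, $r$ and $2^{-j}$.

## 2 Local solutions

### 2.1 The abstract equation

Let the noise symbols have degree $\beta-2$ with $\beta\in(\frac25,1)$, and fix $\gamma$ slightly larger than $2-\beta$. For an interval $I=(s,s+\tau]$ with $\tau\le1$, let $\mathcal D$ be the space $\mathcal D^{\gamma,0}$ of [Hai14, Def. 6.2] on $I\times\mathbf T^d$, with values in the function-like sector and with singular hyperplane $\{t=s\}$. We write $\|F\|_{\mathcal D}$ for its norm. We write $|F|_{\mathcal D}$ for the same expression with the supremum of the coefficient of $\mathbf 1$ left out.

Let $\mathcal R$ be the reconstruction operator and let $\mathcal P$ be the abstract convolution with $P$, started at time $s$. We set $\mathcal J_0F=\mathcal PF$ and $\mathcal J_iF=\mathcal P(F\,\Xi_i)$, both truncated at degree $\gamma$. Smooth functions are identified with their Taylor lifts.

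**Proposition 2.1.** *There is an integer $N_0\geq 1$, independent of $\beta$, such that the following bounds hold uniformly in $I$.*

1. $\|\mathcal RF\|_\infty\le\|F\|_{\mathcal D}$ *and* $\|F\bar F\|_{\mathcal D}\lesssim\|F\|_{\mathcal D}\|\bar F\|_{\mathcal D}$.
2. $\|f(F)\|_{\mathcal D}\lesssim(1+|F|_{\mathcal D})^{N_0}$ *for every smooth $f$ that is bounded together with its derivatives.*
3. $\|\mathcal J_iF\|_{\mathcal D}\lesssim\tau^{\beta/2}\|F\|_{\mathcal D}$ *for $i\ge1$, and* $\|\mathcal J_0F\|_{\mathcal D}\lesssim\tau^{3/4}\|F\|_{\mathcal D}$.
4. *If a smooth function $h$ satisfies $|D^kh|\le(t-s)^{-|k|/2}$ for $1\le|k|\le3$, then $|h|_{\mathcal D}\lesssim1$. If $h$ is also bounded, then $\mathcal R\mathcal J_ih=P*(\mathbf 1_Ih\,\xi_i)$.*

*Proof.* Items 1 and 2 are [Hai14, Props. 6.12 and 6.13] with $\eta=0$. The form of the constant in item 2 is read off from the proof given there. The coefficient of $\mathbf 1$ enters only through its increments and as the argument of derivatives of $f$. Every term is a product whose number of factors is bounded in terms of $\gamma/\beta\le5$.

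For item 3, note that $F\,\Xi_i\in\mathcal D^{\gamma+\beta-2,\beta-2}$ and apply [Hai14, Thm 7.1 and Lemma 7.3] with $\kappa=\beta$. For $\mathcal J_0$, take $\kappa=\frac32$. Item 4 follows from Taylor's formula and the uniqueness of the reconstruction. ∎

The solution to (1.1) with $u(s)=u_0$ is $u=\mathcal RU$, where

$$U=e^{(t-s)\Delta}u_0+\mathcal J_0b(U)+\mathcal J_i\sigma_i(U). \tag{2.1}$$

By Proposition 2.1, the right-hand side is a contraction in $\mathcal D$ once $\tau$ is small in terms of $\|u_0\|_\infty$. The solution depends continuously on $u_0$ and is $\beta$-Hölder continuous for $t>s$. Local solutions can be concatenated as in [Hai14, Prop. 7.11]. This gives a local flow on $\mathcal C(\mathbf T^d,\mathbf R^m)$, and a solution can cease to exist only if its supremum norm diverges.

We now set $N=3N_0$ and fix, for the rest of Sections 2–4,

$$\alpha=\tfrac12-\varepsilon,\qquad 0<(5N+6)\,\varepsilon\le\tfrac12 . \tag{2.2}$$

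In case (S) we also require $5N\varepsilon\le\beta-\frac12$. In case (W) we take $\beta=\alpha$.

In case (W), let $\xi^\lambda$ be the convolution of $\xi$ with a compactly supported mollifier at scale $\lambda$ that is even in $x$. The renormalised lifts of $\xi^\lambda$ converge in probability to the BPHZ model [BHZ19, HP15, CH16, HS24]. For time-independent noise, these results are applied on $\mathbf T^3$ with the kernel $\int K\,dt$.

We need only one explicit formula for this model. For $f,g\in\mathcal C^\infty(\mathbf T^d)$, one has

$$\mathcal R\mathcal J_i(f\mathcal J_jg)=\lim_{\lambda\to0}P*\Bigl(\mathbf 1_I\bigl[f\,\xi_i^\lambda\;P*(\mathbf 1_Ig\,\xi^\lambda_j)-\delta_{ij}C_\lambda fg\bigr]\Bigr) \tag{2.3}$$

uniformly and in probability, where $C_\lambda=\mathbf E[\xi_1^\lambda\,K*\xi_1^\lambda](0)$. Indeed, the left-hand side is continuous in the model, and for the smooth models it solves the renormalised version [BCCH21] of a triangular linear system. The symbols of negative degree with two noises are $\Xi_i\mathcal I(\Xi_j)$, $X\Xi_i\mathcal I(\Xi_j)$ and $\Xi_i\mathcal I(X\Xi_j)$. The renormalisation constants of the last two vanish by symmetry in $x$.

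### 2.2 Expansion around a steep profile

The existence time given by (2.1) deteriorates with the size of the data. The next result only involves the deviation of the data from a smooth profile and the derivatives of that profile.

**Proposition 2.2.** *Let $L\le1$, $\tau=L^2$, $\Lambda\ge1$ and $L^\alpha\le\omega\le1$. Let $A\in\mathcal C^\infty(\mathbf T^d,\mathbf R^m)$ satisfy*

$$\|u(s)-A\|_\infty\le\omega,\qquad\|\nabla A\|_\infty\le\Lambda L^{-1},\qquad\|\nabla^lA\|_\infty\le\omega L^{-l}\quad(2\le l\le6).$$

*If $\Lambda^N\omega$ is smaller than a constant, then $u$ exists on $I=(s,s+\tau]$, satisfies $|u-A|\le1$ there, and*

$$u(s+\tau)=e^{\tau\Delta}u(s)+\bigl(P*(\mathbf 1_I\sigma_i(A)\xi_i)\bigr)(s+\tau)+R,\qquad\|R\|_\infty\lesssim\Lambda^N\omega L^\beta. \tag{2.4}$$

*Furthermore $\|R-R'-R''\|_\infty\lesssim\Lambda^N\omega^3$, where $h=e^{(t-s)\Delta}u(s)-A$ and*

$$R'=\mathcal R\mathcal J_i\bigl(\sigma_i'(A)h\bigr)(s+\tau),\qquad R''=\mathcal R\mathcal J_i\bigl(\sigma_i'(A)\mathcal J_j\sigma_j(A)\bigr)(s+\tau).$$

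*Proof.* Write $h=e^{(t-s)\Delta}(u(s)-A)+\int_0^{t-s}e^{r\Delta}\Delta A\,dr$. This gives

$$|D^kh(t,x)|\lesssim\omega\,(t-s)^{-|k|/2},\qquad|k|\le4,\quad s<t\le s+2\tau. \tag{2.5}$$

Hence $\|h\|_{\mathcal D}\lesssim\omega$. We also have $|A|_{\mathcal D}\lesssim\Lambda$. The modelled distribution $V=U-A$ solves

$$V=h+\mathcal J_0b(A+V)+\mathcal J_i\sigma_i(A+V).$$

Taylor's formula with integral remainder holds for compositions in the function-like sector. On the unit ball of $\mathcal D$, Proposition 2.1 therefore bounds the right-hand side by a multiple of $\omega+\Lambda^{N_0}L^\beta$, and its Lipschitz constant by a multiple of $\Lambda^{N_0}L^\beta$. Since $L^\beta\le\omega$, there is a fixed point in this ball, and $\|V\|_{\mathcal D}\lesssim\Lambda^{N_0}\omega$.

Set $V_1=V-h-\mathcal J_i\sigma_i(A)$, so that $R=\mathcal RV_1(s+\tau)$ and

$$V_1=\mathcal J_0b(A+V)+\mathcal J_i\bigl(\sigma_i(A+V)-\sigma_i(A)\bigr).$$

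The first term is $O(\Lambda^{N_0}L^{3/2})$, and $L^{3/2}\le\min(\omega L^\beta,\omega^3)$. Hence $\|V_1\|_{\mathcal D}\lesssim\Lambda^{2N_0}\omega L^\beta$, which proves (2.4). Expanding to one more order, we have in $\mathcal D$

$$\sigma_i(A+V)-\sigma_i(A)=\sigma_i'(A)\bigl(h+\mathcal J_j\sigma_j(A)\bigr)+\sigma_i'(A)V_1+O\bigl(\Lambda^{N_0}\|V\|_{\mathcal D}^2\bigr).$$

The last two terms are $O(\Lambda^{3N_0}\omega^2)$, and applying $\mathcal J_i$ gains a further factor $L^\beta\le\omega$. ∎

## 3 Modulated noises

The losses $\Lambda^N$ in Proposition 2.2 come from differentiating $\sigma_i(A)$. In this section we show that the leading terms obey bounds in which these derivatives do not appear. Given a large integer $J$, we set

$$L=2^{-J},\qquad\tau=L^2,\qquad M=L^{-1-5\varepsilon},\qquad G=L^{-1-4\varepsilon},\qquad\Theta=L^{-\varepsilon/2}. \tag{3.1}$$

Here $M$ will be the size of the solution, $G\ll M$ the size of the effective force, and $\Theta$ the price of a union bound.

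### 3.1 Profiles

Fix a smooth function $\varphi\ge0$ supported in $(-2,2)^d$ such that

$$\sum_{y\in\mathbf Z^d}\varphi(x-y)=1,\qquad\sum_{y\in\mathbf Z^d}y\,\varphi(x-y)=x. \tag{3.2}$$

One can take the tensor product of hat functions, convolved with an even mollifier. An *interval of level* $j$ is an interval $[n4^{-j},(n+1)4^{-j})\subset[0,T+1)$ with $n\in\mathbf N$.

**Definition 3.1.** For $0\le j\le J$, a *profile of level* $j$ is a function on $[0,T+1)\times\mathbf T^d$ which, on each interval $I$ of level $j$, has the form

$$A(t,x)=\sum_{y\in\mathbf Z^d}\varphi(2^jx-y)\,a_{I,y},\qquad a_{I,y}\in L\mathbf Z^m\cap[-2M,2M]^m,$$

with coefficients that are $2^j$-periodic in $y$. A *cell of level* $j$ is the periodisation $\chi$ of a function $\mathbf 1_I(t)\varphi(2^jx-y)$.

The cells of a given level form a partition of unity. The total number of profiles is huge. On the support of one cell, however, a profile depends on a bounded number of coefficients, and so ranges over a set whose size is polynomial in $L^{-1}$.

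### 3.2 The first chaos

**Lemma 3.2.** *Almost surely, the following holds for all sufficiently large $J$. Let $f$ be a component of one of the $\sigma_i$ or $\sigma_i'$, and let $A$ and $\bar A$ be profiles of levels $j$ and $j+1$. Then, for every $i$ and every test function $\psi$ at scale $r$,*

$$|(f(A)\xi_i)(\psi)|\lesssim\Theta\,(r\wedge2^{-j})^{\alpha-2},$$

$$\bigl|\bigl((f(\bar A)-f(A))\xi_i\bigr)(\psi)\bigr|\lesssim\Theta\,\|\bar A-A\|_\infty\,(r\wedge2^{-j})^{\alpha-2}.$$

*The same bounds hold if the distributions are restricted to an interval of level $j$. In the first bound, $j=J$ is allowed.*

*Proof.* Let $\mathcal F_J$ be the set of all non-zero functions $\chi f(A)$ and $\chi(f(\bar A)-f(A))$, where $\chi$ is a cell of the same level as $A$. It has $O(L^{-N_1})$ elements, for some $N_1$ independent of $J$.

Let $g\in\mathcal F_J$. By (1.2), applied after smoothing the time cutoffs, $(g\xi_i)(\psi)$ is Gaussian with variance $O(\|g\|_\infty^2r^{-3})$. No derivative of $g$ enters this bound. Since $\alpha-2<-\frac32$, the wavelet characterisation of $\mathcal C^{\alpha-2}$ [Hai14, Prop. 3.20] and the equivalence of Gaussian moments give

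$$\mathbf E\|g\xi_i\|_{\alpha-2}^p\lesssim_p\|g\|_\infty^p$$

for every $p$. The probability that $\|g\xi_i\|_{\alpha-2}>\Theta\|g\|_\infty$ for some $g\in\mathcal F_J$ is thus $O(L^{p\varepsilon/2-N_1})$. For large $p$ this is summable in $J$, so almost surely it does not occur for large $J$.

Now decompose the distributions in the statement over the cells of level $j$. If $r\le2^{-j}$, only boundedly many cells meet the support of $\psi$, and the claim follows. If $r>2^{-j}$, there are $O((2^jr)^{d+2})$ such cells. Near each of them, $\psi$ agrees with $O((2^jr)^{-d-2})$ times a test function at a scale comparable to $2^{-j}$. Summing over the cells gives the claim. ∎

**Lemma 3.3.** *Let $J$ be as in Lemma 3.2. Suppose that, in Proposition 2.2, the interval $I$ has level $J$ and $A$ is a profile of level $J$ restricted to $I$. Then $\|e^{\tau\Delta}R'\|_\infty\lesssim\Theta\,\omega L^\alpha$.*

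*Proof.* The value $e^{\tau\Delta}R'(x)$ is the pairing of $\mathbf 1_I\sigma_i'(A)\xi_i$ with the function

$$(t,y)\mapsto h(t,y)\,P(s+2\tau-t,x-y).$$

Decompose this function by a smooth Whitney partition of unity on $\{s<t<s+\frac32\tau\}$. The pieces live at dyadic scales $r\lesssim L$ and are supported where $t-s\sim r^2$. By (2.5), the piece centred at $y$ is a test function at scale $r$, multiplied by $O(\omega\,r^{d+2}L^{-d}e^{-|x-y|/L})$. By Lemma 3.2, the pieces at scale $r$ contribute

$$O\bigl(\Theta\,r^{\alpha-2}\cdot\omega\,r^{d+2}L^{-d}\cdot(L/r)^d\bigr)=O(\Theta\,\omega\,r^\alpha)$$

in total. It remains to sum over $r$. ∎

### 3.3 The second chaos

This subsection is only needed in case (W).

**Lemma 3.4.** *In case (W), the following holds almost surely for all sufficiently large $J$. For every interval $I$ of level $J$ and every profile $A$ of level $J$, one has $\|e^{\tau\Delta}R''\|_\infty\lesssim\Theta L$.*

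*Proof.* Let $f,g\in\mathcal C^\infty(\mathbf T^d)$ be deterministic, bounded by $1$, and supported within distance $O(L)$ of points $y_1$ and $y_2$ respectively. Set

$$Z=e^{\tau\Delta}\,\mathcal R\mathcal J_i(f\mathcal J_jg)(s+\tau),\qquad w(x)=e^{-(|x-y_1|+|x-y_2|)/L},$$

with distances taken on the torus. We claim that, for every $p>d$,

$$\mathbf E\sup_x|Z(x)/w(x)|^p\lesssim_pL^{p-d}, \tag{3.3}$$

uniformly in $f$ and $g$.

The lemma follows from (3.3). Indeed, decompose $\sigma_i'(A)$ and $\sigma_j(A)$ over the cells of level $J$ and use the bilinearity of $Z$ in $(f,g)$. Only polynomially many triples $(I,f,g)$ arise in this way. As in Lemma 3.2, almost surely all of them satisfy $|Z|\lesssim\Theta Lw$ for large $J$. The sum of $w(x)$ over all pairs of cells is bounded.

To prove (3.3), write $z=(t,y)$ and $\psi_x(z)=P(s+2\tau-t,x-y)f(y)$. By (2.3), $Z(x)$ is the limit of

$$Z^\lambda(x)=\int_{I\times\mathbf T^d}\psi_x(z)\Bigl(\xi_i^\lambda(z)\,\bigl(P*\mathbf 1_Ig\xi_j^\lambda\bigr)(z)-\delta_{ij}C_\lambda g(y)\Bigr)dz .$$

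For $r\le\tau$, $y\in\operatorname{supp}f$ and $y'\in\operatorname{supp}g$, we have

$$|\psi_x(z)|\lesssim L^{-d}e^{-2|x-y_1|/L},\qquad P(r,y-y')\lesssim e^{-|y_1-y_2|/L}P(2r,y-y').$$

The product of the two exponentials is at most $w(x)$.

Consider first the component of $Z^\lambda(x)$ in the second chaos. Mollification is bounded on $L^2$, uniformly in $\lambda$. The variance is therefore bounded by a multiple of $w(x)^2$ times

$$L^{-2}\cdot L^3\int_0^\tau\|P(2r)\|_{L^2}^2\,dr\lesssim L^2$$

for space-time white noise in dimension one, and times

$$\tau^2L^{-6}\cdot L^3\Bigl(\int_0^\tau\|P(2r)\|_{L^2}\,dr\Bigr)^2\lesssim L^2$$

for spatial white noise in dimension three.

The expectation vanishes unless $i=j$. In that case, denote by $\varrho_\lambda$ the covariance of $\xi_i^\lambda$. Then

$$\mathbf EZ^\lambda(x)=\int_{I\times\mathbf T^d}\psi_x(z)\Bigl(\int_{I\times\mathbf T^d}(P\varrho_\lambda)(z-z')\,g(y')\,dz'-C_\lambda g(y)\Bigr)dz .$$

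The function $P\varrho_\lambda$ is even in space, is supported in $\{|y|\lesssim\lambda\}$, and has $L^1$ norm $O(\lambda^{-1})$ over bounded times. Replacing $g(y')$ by $g(y)$ therefore costs $O_g(\lambda)$, which vanishes in the limit. What remains is

$$\int_{I\times\mathbf T^d}\psi_x(z)g(y)\,c_\lambda(t-s)\,dz,\qquad c_\lambda(r)=\int_{[0,r]\times\mathbf T^d}P\varrho_\lambda-C_\lambda .$$

For space-time white noise, $c_\lambda(r)=O(\lambda)$ unless $r\lesssim\lambda^2$, in which case $c_\lambda(r)=O(\lambda^{-1})$. The integral thus tends to zero. For spatial white noise,

$$|c_\lambda(r)|\lesssim1+\int_r^1\|P(r')\|_\infty\,dr'\lesssim r^{-1/2}.$$

Since $fg\neq0$ forces $|y_1-y_2|\lesssim L$, the integral is $O(Lw(x))$.

The same bounds hold for $L\nabla Z^\lambda(x)$, because only $\psi_x$ depends on $x$. All moments are equivalent on the first two Wiener chaoses. Applying Morrey's inequality on each of $L^{-d}$ cubes of side $L$, and then Fatou's lemma, gives (3.3). ∎

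We summarise what has been gained.

**Corollary 3.5.** *Almost surely, the following holds for all sufficiently large $J$. Suppose that the assumptions of Proposition 2.2 on $A$ hold for an interval and a profile of level $J$, with $\Lambda\lesssim L^{-5\varepsilon}$ and $\omega\lesssim L^{\alpha-\varepsilon}$. Then its conclusions hold, and*

$$\|R\|_\infty\lesssim L^\alpha,\qquad\|e^{\tau\Delta}R\|_\infty\lesssim\tau G. \tag{3.4}$$

*Proof.* By (2.2), $\Lambda^N\omega\lesssim L^{1/2-(5N+2)\varepsilon}$ tends to $0$. Proposition 2.2 therefore applies and gives the first bound. Note that $\tau G=L^{1-4\varepsilon}$.

In case (S), the second bound follows from $\|R\|_\infty\lesssim L^{1/2+\beta-(5N+2)\varepsilon}\le L^{1-2\varepsilon}$. In case (W), Lemmas 3.3 and 3.4 give

$$\|e^{\tau\Delta}R\|_\infty\lesssim\Theta L^{2\alpha-\varepsilon}+\Theta L+L^{3/2-(5N+6)\varepsilon}\lesssim L^{1-4\varepsilon}.\qquad∎$$

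## 4 The a priori bound

From now on, the argument is deterministic. We fix a realisation of the noise for which the conclusions of Section 3 hold. We fix $u_0\in\mathcal C^\alpha$ and let $u$ be the solution started from $u_0$ at time $0$.

Write $t_n=n\tau$ and $\mathcal T_n=\{t_0,\dots,t_n\}$. For a function $v$ on $\mathcal T_n\times\mathbf T^d$, let $[v]_j$ be the least number with the following property. For every $(t,x)\in\mathcal T_n\times\mathbf R^d$ there is an affine map $\ell$ such that

$$|v(t',y)-\ell(y)|\le[v]_j\qquad\text{whenever }t'\in\mathcal T_n,\quad|t'-t|\le4^{-j},\quad\max_l|y_l-x_l|\le2^{1-j}.$$

This is a seminorm. We will show that $u$ looks like the sum of a smooth function of size $M$ and a Hölder continuous function of size $L^{-\varepsilon}$. Accordingly, we set

$$\omega_j=M4^{-j}+L^{-\varepsilon}2^{-\alpha j}$$

and note that $L^\alpha\le\omega_J\lesssim L^{\alpha-\varepsilon}$. Our induction hypothesis is:

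$(\mathrm H_n)$ *The solution exists on $[0,t_n]$. On $\mathcal T_n\times\mathbf T^d$, it satisfies $|u|\le M$ and $[u]_j\le\omega_j$ for $0\le j\le J$.*

### 4.1 Reconstruction of the force

Assume $(\mathrm H_n)$. For $j\le J$, let $A_j$ be the profile of level $j$ whose coefficient $a_{I,y}$ is a point of $L\mathbf Z^m$ nearest to $u(t_I\wedge t_n,2^{-j}y)$. Here $t_I$ is the left endpoint of $I$.

**Lemma 4.1.** *One has $\|A_{j+1}-A_j\|_\infty\lesssim\omega_j$ for $j<J$. Moreover, for $k\le n$ and $2\le l\le6$,*

$$\|u(t_k)-A_J(t_k)\|_\infty\lesssim\omega_J,\qquad\|\nabla A_J\|_\infty\lesssim M,\qquad\|\nabla^lA_J\|_\infty\lesssim\omega_JL^{-l}.$$

*Proof.* Fix $(t,x)$ and let $I$ be the interval of level $j$ containing $t$. Let $\ell$ be the affine map given by the bound $[u]_j\le\omega_j$ at the point $(t_I\wedge t_n,x)$. All coefficients of $A_j$ and $A_{j+1}$ that contribute at $(t,x)$ are within $O(\omega_j)$ of the corresponding values of $\ell$, since the rounding error is $O(L)$. By (3.2), it follows that

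$$|\nabla^l(A_j-\ell)|+|\nabla^l(A_{j+1}-\ell)|\lesssim2^{jl}\omega_j$$

at $(t,x)$, where the second term is omitted if $j=J$. This gives all the claims except the gradient bound. For that one, we have

$$\|\nabla A_J\|_\infty\lesssim\|\nabla A_0\|_\infty+\sum_{j<J}2^j\omega_j\lesssim M+L^{\alpha-1-\varepsilon}\lesssim M.\qquad∎$$

The distribution $\sigma_i(A_j)\xi_i$ is our description of the force at scale $2^{-j}$. The next lemma is the corresponding reconstruction bound. It follows the telescoping argument of [Hai14, Thm 3.10], but the sum is stopped at scale $L$.

**Lemma 4.2.** *The distribution $\zeta=\sigma_i(A_J)\xi_i$ satisfies*

$$|\zeta(\psi)|\lesssim\Theta\,r^{\alpha-2}+G$$

*for every test function $\psi$ at scale $r\le1$.*

*Proof.* Let $j_0\le J$ be the least integer with $4^{j_0}\ge M$. Let $j$ be an integer in $[j_0,J]$ that is closest to $\log_2(1/r)$. We write

$$\zeta=\sigma_i(A_j)\xi_i+\sum_{l=j}^{J-1}\bigl(\sigma_i(A_{l+1})-\sigma_i(A_l)\bigr)\xi_i .$$

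By Lemma 3.2, the first term contributes $O(\Theta r^{\alpha-2}+\Theta M^{1-\alpha/2})$. If the sum is not empty, then $2^{-j}\lesssim r$. By Lemmas 3.2 and 4.1, it contributes at most a multiple of

$$\Theta\sum_{l=j_0}^{J}\omega_l\,2^{(2-\alpha)l}\lesssim\Theta\bigl(M^{1-\alpha/2}+L^{2\alpha-2-\varepsilon}\bigr).$$

Since $\varepsilon\le\frac1{42}$ by (2.2), we have $M^{1-\alpha/2}\le L^{-1}$. Finally, $\Theta L^{2\alpha-2-\varepsilon}=\Theta L^{-1-3\varepsilon}\le G$. ∎

**Remark 4.3.** Using only the regularity of $\xi$, the best available bound on the large-scale force would be of order $M^{2-\alpha}$. Lemma 4.2 replaces it by $G\ll M$. This is where the resonance described in the introduction is excluded.

### 4.2 Closing the induction

**Proposition 4.4.** *There are $C$ and $J_0$, depending on the realisation but not on $u_0$, with the following property. If $J\ge J_0$ and $L^{-\varepsilon}\ge C\|u_0\|_{\mathcal C^\alpha}$, then $u$ exists on $[0,T]$ and satisfies $|u|\le3M$ there.*

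*Proof.* Hypothesis $(\mathrm H_0)$ holds if $C$ is large. Assume $(\mathrm H_n)$ for some $n$ with $t_n<T$. By Lemma 4.1, Corollary 3.5 applies on each interval $(t_k,t_{k+1}]$ with $k\le n$. We use it with $A=A_J(t_k)$, with $\Lambda$ a multiple of $ML=L^{-5\varepsilon}$, and with $\omega$ a multiple of $\omega_J$.

In particular, $u$ exists up to time $t_{n+1}$, and $|u|\le|A_J|+1\le3M$ up to that time. Iterating (2.4), we obtain for $t\in\mathcal T_{n+1}$

$$u(t)=e^{t\Delta}u_0+(P*\zeta)(t)+E(t),\qquad E(t)=\sum_{t_{k+1}\le t}e^{(t-t_{k+1})\Delta}R_k, \tag{4.1}$$

where every $R_k$ satisfies (3.4). We bound the three terms on $\mathcal T_{n+1}$, for $j\le J$. We use that $[v]_j\le\|v\|_\infty$, and that a smooth function satisfies $[v]_j\lesssim4^{-j}(\|\nabla^2v\|_\infty+\|\partial_tv\|_\infty)$.

*The initial condition.* The function $e^{t\Delta}u_0$ is parabolically $\alpha$-Hölder continuous. Hence $[e^{t\Delta}u_0]_j\lesssim\|u_0\|_{\mathcal C^\alpha}2^{-\alpha j}$.

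*The force.* Up to a smooth kernel, whose contribution is $O(G)$ together with its derivatives, $P$ is a sum $\sum_{l\ge0}P_l$. Each $D^kP_l$ is $O(2^{(|k|-2)l})$ times a test function at scale $2^{-l}$. By Lemma 4.2,

$$\|D^kP_l*\zeta\|_\infty\lesssim2^{|k|l}\bigl(\Theta\,2^{-\alpha l}+G\,4^{-l}\bigr).$$

We use this with $k=0$ for $l\ge j$ and with $|k|=2$ for $l<j$. This gives

$$[P*\zeta]_j\lesssim\Theta\,2^{-\alpha j}+JG\,4^{-j},\qquad\|P*\zeta\|_\infty\lesssim G.$$

*The errors.* By (3.4), every term of $E(t)$ is $O(\tau G)$, except for the one with $t_{k+1}=t$, which is $O(L^\alpha)$. Thus $\|E\|_\infty\lesssim G$.

Next, fix $t\in\mathcal T_{n+1}$ and consider times $t'$ with $|t'-t|\le4^{-j}$. The sum defining $E(t')$ has $O(4^{-j}/\tau)$ terms with $t_{k+1}>t-3\cdot4^{-j}$. Together they are $O(G4^{-j}+L^\alpha)$.

For the remaining terms, $t'-t_{k+1}\ge2\cdot4^{-j}\ge2\tau$. Write each of them as $e^{(t'-t_{k+1}-\tau)\Delta}e^{\tau\Delta}R_k$. Their sum is then smooth in $(t',x)$. Its time derivative and its second spatial derivatives are bounded by a multiple of

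$$\sum_k\frac{\tau G}{t'-t_{k+1}}\lesssim JG.$$

Since $L^\alpha\le2^{-\alpha j}$, we conclude that $[E]_j\lesssim2^{-\alpha j}+JG4^{-j}$.

Collecting these bounds, we have on $\mathcal T_{n+1}$

$$[u]_j\le C_1\bigl(\|u_0\|_{\mathcal C^\alpha}+\Theta\bigr)2^{-\alpha j}+C_1JG\,4^{-j},\qquad|u|\le\|u_0\|_\infty+C_1G,$$

where $C_1$ does not depend on $n$, $J$ or $u_0$. By (3.1), $\Theta=o(L^{-\varepsilon})$ and $JG=o(M)$ as $J\to\infty$. Hence $(\mathrm H_{n+1})$ holds if $C\ge2C_1$ and $J_0$ is large enough. ∎

*Proof of Theorem 1.2.* Given $u_0\in\mathcal C^\alpha$, take the least $J$ allowed by Proposition 4.4. Then the solution exists on $[0,T]$, and

$$|u|\le3M\le C_T\bigl(1+\|u_0\|_{\mathcal C^\alpha}\bigr)^{(1+5\varepsilon)/\varepsilon}.$$

The exceptional null set is that of Section 3, and it does not depend on $u_0$. This proves the stated bound.

The same argument applies to the noise shifted by any rational time, and for every integer $T$. Outside of a single null set, all solutions started at a rational time from data in $\mathcal C^\alpha$ are therefore global. A solution started at an arbitrary time $s$ from continuous data exists for a short while, and it belongs to $\mathcal C^\alpha$ at some rational time $s'>s$. It is thus global as well. Continuity and the flow property are inherited from the local flow of Section 2.1. ∎

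## 5 An explosive model

In this section we prove Theorem 1.3. We first construct a smooth solution that explodes, and then show that the noise driving it can be lifted to a model that remains bounded through the explosion time.

### 5.1 The noise

Split $[0,T_\star)$, with $T_\star=\pi^2/6$, into consecutive intervals $I_n$ of length $n^{-2}$, $n\ge1$. Let $I_n'$ be the middle third of $I_n$. Choose smooth non-decreasing functions $a_1,a_2$ on $[0,T_\star)$ as follows.

- They start from $a_1(0)=1$ and $a_2(0)=2$.
- Across $I_n'$, the function $a_1$ is multiplied by $4$ if $n$ is odd, and $a_2$ is multiplied by $4$ if $n$ is even.
- Otherwise they are constant.

On $I_n$, both functions are then comparable to $2^n$, and we can arrange that their derivatives are $O(n^22^n)$. With $y=2\pi x_1$ and $\nu=4\pi^2$, set

$$u^1=e^{-\nu t}a_1(t)\cos y,\qquad u^2=e^{-\nu t}a_2(t)\sin y .$$

Define the noise on $[0,T_\star)$ by

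$$\xi_1+\mathrm i\xi_2=e^{-\nu t}\dot a_1\cos y\;e^{\mathrm iu^2}=-\mathrm i\,\frac{\dot a_1}{a_2}\,\partial_ye^{\mathrm iu^2},$$

$$\xi_3+\mathrm i\xi_4=e^{-\nu t}\dot a_2\sin y\;e^{\mathrm iu^1}=\mathrm i\,\frac{\dot a_2}{a_1}\,\partial_ye^{\mathrm iu^1},$$

and set it to zero at other times. Then $u$ is a classical solution to (1.3) on $[0,T_\star)$, and $\|u(t)\|_\infty\to\infty$ as $t\to T_\star$. Denote by $\xi^{(n)}$ the restriction of $\xi$ to $I_n$, which is smooth and supported in $I_n'$.

**Lemma 5.1.** *One has $\|\xi^{(n)}\|_{\beta-2}\lesssim\theta_n$, where $\theta_n=n^22^{-(1-\beta)n/2}$.*

*Proof.* By van der Corput's lemma, the integral of $e^{\mathrm i\mu\sin y}$ over any interval of bounded length is $O(\mu^{-1/2})$. Integrating by parts, the pairing of this function with a test function at scale $r$ is bounded by a multiple of

$$1\wedge(\mu^{1/2}r)^{-1}\le(\mu^{1/2}r)^{\beta-1}.$$

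The same holds with $\cos y$ in place of $\sin y$. On $I_n$ we have $\mu\sim2^n$. The derivative $\partial_y$ costs a factor $r^{-1}$, and the prefactors $\dot a_1/a_2$ and $\dot a_2/a_1$ are $O(n^2)$. ∎

In particular, $\xi=\sum_n\xi^{(n)}$ belongs to $\mathcal C^{\beta-2}$, and $Y_j=K*\xi_j$ is parabolically $\beta$-Hölder continuous.

### 5.2 The model

Since $\beta>\frac23$, the symbols of negative degree are $\Xi_i$, $X_l\Xi_i$ and $\Xi_i\mathcal I(\Xi_j)$. To specify an admissible model, it suffices to give distributions $\eta_{ij}$ such that

$$\bigl|\bigl(\eta_{ij}-Y_j(z)\,\xi_i\bigr)(\psi)\bigr|\lesssim r^{2\beta-2} \tag{5.1}$$

for all test functions $\psi$ at scale $r$ centred at $z$. One then sets $\Pi_z(\Xi_i\mathcal I(\Xi_j))=\eta_{ij}-Y_j(z)\xi_i$. The symbols of positive degree are determined by [Hai14, Prop. 3.31 and Thm 5.14].

Call $i$ and $j$ *alike* if both belong to $\{1,2\}$ or both belong to $\{3,4\}$.

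**Lemma 5.2.** *There are distributions $\eta_{ij}$ satisfying (5.1) such that, whenever $i$ and $j$ are not alike, $\eta_{ij}$ equals the classical product $Y_j\xi_i$ on $\{t<T_\star\}$.*

*Proof.* The map $z\mapsto Y_j(z)\Xi_i$ belongs to $\mathcal D^{2\beta-2}$. If $i$ and $j$ are alike, let $\eta_{ij}$ be any reconstruction of it. One exists by [Hai14, Thm 3.10], which does not require a positive exponent for existence.

Otherwise, set $\eta_{ij}=\sum_nY_j\xi_i^{(n)}$. If $\xi_i^{(n)}\ne0$, then $\xi_j$ vanishes on all of $I_n$. Let $\chi_n$ be a cutoff in time which equals $1$ within distance $|I_n|/12$ of $I_n'$ and vanishes beyond distance $|I_n|/6$. Since $K$ is smooth away from the origin, with derivatives that blow up polynomially, the derivatives of $\tilde Y=\chi_nY_j$ up to order three are $O(n^{C})$ for some $C$. We write

$$\bigl(Y_j-Y_j(z)\bigr)\xi_i^{(n)}=\bigl(\tilde Y-\tilde Y(z)\bigr)\xi_i^{(n)}+\bigl(\tilde Y(z)-Y_j(z)\bigr)\xi_i^{(n)} .$$

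Tested against $\psi$, the first term is $O(n^C\theta_nr^{\beta-1})$ by Lemma 5.1. The second term vanishes unless $r\gtrsim1/n$, in which case it is $O(\theta_nr^{\beta-2})=O(n\theta_nr^{2\beta-2})$. Since $\theta_n$ decays exponentially, the series converges and satisfies (5.1). ∎

*Proof of Theorem 1.3.* Take the model given by Lemma 5.2. Let $U$ be the solution to (2.1) with initial condition $u(0)$, and write $\bar u=\mathcal RU$. The coefficient of $\mathcal I(\Xi_j)$ in $U$ is $\sigma_j(\bar u)$. The coefficient of $\Xi_i\mathcal I(\Xi_j)$ in $\sigma_i(U)\Xi_i$ is therefore $\sigma_i'(\bar u)\sigma_j(\bar u)$.

For the system (1.3), this coefficient vanishes when $i$ and $j$ are alike. Indeed, $\sigma_j$ then points along one coordinate axis, while $\sigma_i$ depends only on the other coordinate.

On $\{t<T_\star\}$, all symbols that occur in $\sigma_i(U)\Xi_i$ are thus realised by classical products of smooth functions. It follows that $\mathcal R(\sigma_i(U)\Xi_i)=\sigma_i(\bar u)\xi_i$ there, so that $\bar u$ solves (1.3) classically. By uniqueness for the classical equation, $\bar u=u$. Hence the solution explodes at time $T_\star$. ∎

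**Remark 5.3.** The noise of this section violates Lemma 3.2 in the strongest way. Its norm on $I_n$ is exponentially small in $n$, but multiplying it by $\sigma_i(u)$ produces a smooth force of size $n^22^n$.

## References

- [BC24] B. Bringmann and S. Cao. Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions. arXiv:2403.16878.
- [BC26] B. Bringmann and S. Cao. Global well-posedness of the dynamical sine-Gordon model up to $6\pi$. *Ann. Probab.* 54 (2026), 1564–1607.
- [BCCH21] Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer. Renormalising SPDEs in regularity structures. *J. Eur. Math. Soc.* 23 (2021), 869–947.
- [BGHZ22] Y. Bruned, F. Gabriel, M. Hairer and L. Zambotti. Geometric stochastic heat equations. *J. Amer. Math. Soc.* 35 (2022), 1–80.
- [BHZ19] Y. Bruned, M. Hairer and L. Zambotti. Algebraic renormalisation of regularity structures. *Invent. Math.* 215 (2019), 1039–1156.
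- [CFW26] A. Chandra, G. de Lima Feltes and H. Weber. A priori bounds for the generalised parabolic Anderson model. *Comm. Pure Appl. Math.* 79 (2026), 1315–1394.
- [CH16] A. Chandra and M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.
- [Dav07] A. M. Davie. Uniqueness of solutions of stochastic differential equations. *Int. Math. Res. Not.* (2007), rnm124.
- [DGT12] A. Deya, M. Gubinelli and S. Tindel. Non-linear rough heat equations. *Probab. Theory Related Fields* 153 (2012), 97–147.
- [ES26] S. Esquivel and F. Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.
- [Fla95] F. Flandoli. *Regularity Theory and Stochastic Flows for Parabolic SPDEs.* Gordon and Breach, 1995.
- [Hai14] M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014), 269–504.
- [HN22] R. Hesse and A. Neamţu. Global solutions for semilinear rough partial differential equations. *Stoch. Dyn.* 22 (2022).
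- [HP15] M. Hairer and É. Pardoux. A Wong–Zakai theorem for stochastic PDEs. *J. Math. Soc. Japan* 67 (2015), 1551–1604.
- [HS24] M. Hairer and R. Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. *Arch. Ration. Mech. Anal.* 248 (2024).
- [HZ24] M. Hairer and W. Zhao. Ergodicity of 2D singular stochastic Navier–Stokes equations. arXiv:2411.03482.
- [Kun90] H. Kunita. *Stochastic Flows and Stochastic Differential Equations.* Cambridge University Press, 1990.
- [LS11] X.-M. Li and M. Scheutzow. Lack of strong completeness for stochastic flows. *Ann. Probab.* 39 (2011), 1407–1421.
- [MZZ08] S.-E. A. Mohammed, T. Zhang and H. Zhao. The stable manifold theorem for semilinear stochastic evolution equations and stochastic partial differential equations. *Mem. Amer. Math. Soc.* 196 (2008).
- [SZZ26a] H. Shen, R. Zhu and X. Zhu. Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus. *Stoch. Partial Differ. Equ. Anal. Comput.* 14 (2026).
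- [SZZ26b] H. Shen, R. Zhu and X. Zhu. Global well-posedness for generalized parabolic Anderson model on the whole plane. arXiv:2606.26681.
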